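\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{question}{Question}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\x}{\mathbf x}
\newcommand{\bF}{\mathbf F}
\newcommand{\bN}{\mathbf N}
\newcommand{\bU}{\mathbf U}
\newcommand{\bu}{\mathbf u}

\title[Forms in many variables over thin sets]{Forms in many variables over thin sets and a reduction to Vinogradov's system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count solutions of polynomial systems of large rank when the variables are restricted to a given, possibly very sparse, set of integers. We show that the Hardy--Littlewood formula holds for all such systems of degree at most $d$ if and only if it holds for Vinogradov's system of degree $d$. The proof gives a counting lemma for arbitrary weights. We also obtain the asymptotic formula for a form of large rank in integers with missing digits.
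\end{abstract}

\maketitle

\section{Introduction}

Let $\bF=(F_1,\dots,F_R)$ be a system of polynomials in $\Z[x_1,\dots,x_n]$ of degrees $1\le d_j\le d$, and put $D=d_1+\dots+d_R$. Our aim is to count the solutions of $\bF(\x)=\bN$ with all variables in a prescribed set $\mathcal A$. Writing $\mathcal A_P=\mathcal A\cap[1,P]$, one hopes for a formula
\begin{equation}\label{hope}
\#\{\x\in\mathcal A_P^n:\bF(\x)=\bN\}=(\mathfrak I\,\mathfrak S+o(1))\,|\mathcal A_P|^nP^{-D},
\end{equation}
in which $\mathfrak I$ and $\mathfrak S$ depend on $\mathcal A$ only through its distribution in long intervals and in residue classes.

Degenerate systems must be excluded. The \emph{rank} $h(W)$ of a rational form $W$ is the least $h$ for which
\begin{equation}\label{rank}
W=A_1B_1+\dots+A_hB_h
\end{equation}
with rational forms $A_i,B_i$, where each $A_i$ is one of the variables or satisfies $0<\deg A_i<\deg W$. For a linear form this is the number of non-zero coefficients. In higher degree it is the usual $h$-invariant, and it is at least $n/2$ if $W$ is non-singular. We let $h(\bF)$ be the least rank of a non-trivial rational linear combination of leading forms of those $F_j$ which share a common degree.

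For unrestricted variables we have the classical work of Birch \cite{Birch} and Schmidt \cite{Schmidt}. The best bound in the literature for a single form is due to Diao and Wurzinger \cite{DW}.

\begin{mainthm}
If all $d_j\ge2$ and $h(\bF)$ is large in terms of $d$ and $R$, then \eqref{hope} holds for $\mathcal A=\mathbb N$.
\end{mainthm}

Some fifty years after Birch, Cook and Magyar \cite{CM} treated prime variables. Yamagishi \cite{Yam} allowed differing degrees, and Liu and Zhao \cite{LZ} greatly reduced the number of variables.

\begin{mainthm}\label{B}
If $h(\bF)$ is large in terms of $d$ and $R$, then \eqref{hope} holds when $\mathcal A$ is the set of primes.
\end{mainthm}

Very recently Wang \cite{Wang} dealt with one form in $(\log P)^A$-friable variables, for large $A$. All these results concern particular sets. Weyl differencing is of little use on a general sparse set, which need not contain any additive cubes, and discarding the restriction to $\mathcal A$ costs a power of its density. For \emph{diagonal} equations the exponential sum factorises, and there is a general theory. Biggs and Brandes \cite{BB} showed that a mean value estimate and a Weyl estimate, together with distribution in residue classes, suffice in that case. Green \cite{GreenDigits} solved Waring's problem in integers with only two permitted digits.

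Some hypothesis beyond local equidistribution is needed even for dense sets. The set of $x$ with $\|\sqrt2x^d\|<1/(10n)$ is evenly distributed in every residue class, but on it $x_1^d+\dots+x_n^d$ omits all $N$ with $\|\sqrt2N\|\ge1/10$. This leads to the following problem.

\begin{question}\label{Q}
For which sets $\mathcal A$ does the expected asymptotic formula hold for all systems of large rank?
\end{question}

For dense sets, a version of this question appears in Green's list of open problems \cite{Green100}; see Keil \cite{Keil} for work on quadratic forms in dense variables. We answer Question \ref{Q} for dense and sparse sets alike.

\section{Main results}

Let $P$ be a positive integer. A \emph{weight} is a function $w:\Z\to\mathbb C$ supported in $[-P,P]$, and a \emph{measure} is a non-negative weight of total mass $1$. The main example is the uniform measure on $\mathcal A_P$. We put
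\[
f_w(\alpha)=\sum_xw(x)e(\alpha_1x+\dots+\alpha_dx^d),\qquad
\Sigma(\bN)=\sum_{\bF(\x)=\bN}w_1(x_1)\cdots w_n(x_n).
\]
Our first hypothesis is Vinogradov's mean value estimate: for some positive integer $s$ and some constant $K$,
\begin{equation}\label{M}
\int_{[0,1]^d}|f_\mu(\alpha)|^{2s}\,d\alpha\le KP^{-d(d+1)/2}.
\end{equation}
This alone implies that $\Sigma(\bN)$ is controlled by polynomial phases in any one variable.

\begin{theorem}\label{thm1}
There is a number $h_0=h_0(d,R,s)$ with the following property. Suppose that $h(\bF)\ge h_0$, that $\mu_2,\dots,\mu_n$ are measures satisfying \eqref{M}, and that $|w_i|\le\mu_i$ for $i\ge2$. Then for every weight $w_1$ and every $\bN\in\Z^R$,
\[
\Sigma(\bN)\ll P^{-D}\sup_\alpha|f_{w_1}(\alpha)|.
\]
The implied constant depends only on $\bF$, $d$, $s$ and $K$.
\end{theorem}

\begin{corollary}\label{cor}
Let $h(\bF)$ be large in terms of $d$ and $R$. Let $\mathcal A\subset[1,P]$ and $0\le\delta\le1$, and suppose that $|\sum_{1\le x\le P}(1_{\mathcal A}(x)-\delta)e(g(x))|\le\eta P$ for all real polynomials $g$ of degree at most $d$. Then
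\[
\#\{\x\in\mathcal A^n:\bF(\x)=\bN\}=\delta^n\,\#\{\x\in[1,P]^n:\bF(\x)=\bN\}+O(\eta P^{n-D}).
\]
\end{corollary}

For asymptotic formulae we let $P\to\infty$ along some sequence and allow the measures to depend on $P$. Define the \emph{height}
\[
H_a(\theta)=\min_{q\ge1}\big(q+P^a\|q\theta\|\big).
\]
We call $\mu$ \emph{admissible with exponent $s$} if \eqref{M} holds with a fixed $K$ for all large $P$, and
\begin{equation}\label{W}
\lim_{Q\to\infty}\limsup_{P\to\infty}\ \sup\big\{|f_\mu(\alpha)|:\max_{a\le d}H_a(\alpha_a)>Q\big\}=0.
\end{equation}
Note that \eqref{W} asks for no rate of decay.

Now take $w_i=\mu_i$, and let $\Sigma_Q(\bN)$ be the average of $\Sigma$ over the window
\[
\mathcal W_Q(\bN)=\{\bN'\in\Z^R:\bN'\equiv\bN\bmod Q!,\ |N_j'-N_j|\le P^{d_j}/Q\text{ for all }j\}.
\]
This is the local prediction for $\Sigma(\bN)$, since it only involves congruences and coarse inequalities. We say that the \emph{Hardy--Littlewood formula} holds if
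\begin{equation}\label{HL}
\lim_{Q\to\infty}\limsup_{P\to\infty}\ \sup_{\bN}P^D|\Sigma(\bN)-\Sigma_Q(\bN)|=0.
\end{equation}
This formulation does not require the local distribution of the $\mu_i$ to converge. When it does converge, our proofs also give \eqref{hope} in its familiar form; see Lemma \ref{euler}.

\begin{theorem}\label{thm2}
\textup{(a)} If $\mu_1,\dots,\mu_n$ are admissible with exponent $s$ and $h(\bF)\ge h_0(d,R,s)$, then the Hardy--Littlewood formula holds.

\textup{(b)} Conversely, suppose that the formula holds for Vinogradov's system
\begin{equation}\label{vino}
x_1^a+\dots+x_s^a-x_{s+1}^a-\dots-x_{2s}^a=N_a\qquad(1\le a\le d),
\end{equation}
with all measures equal to $\mu$. Then $\mu$ is admissible with exponent $s$.
\end{theorem}

The system \eqref{vino} has rank at least $s$. Hence a set obeys the Hardy--Littlewood formula for all systems of degree at most $d$ and large rank if and only if it does so for \eqref{vino} with some $s$.

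Any Weyl inequality $f_\mu(\alpha)\ll(\max_aH_a(\alpha_a))^{-\delta}$ with $\delta>0$ implies admissibility, by \eqref{hint} below. For the primes, the two hypotheses go back to Vinogradov and Hua \cite{Hua}, so we recover Theorem \ref{B}. Admissibility also survives a change of $O(P^{-\delta})$ in $f_\mu$, at the cost of increasing $s$. By Hoeffding's inequality, Theorem \ref{thm2} therefore applies to almost all subsets of $[1,P]$ with $P^\theta$ elements, for any fixed $\theta>0$. Finally, \eqref{M} passes to relatively dense subsets, for which only \eqref{W} has to be checked.

Integers with missing digits are not admissible, because $f_\mu$ remains large when $\alpha_1$ is a suitable fraction whose denominator is a power of the base. For a single non-linear equation this turns out not to matter.

\begin{theorem}\label{thm3}
There is an absolute constant $C$ with the following property. Let $\mathcal E\subset\{0,\dots,g-1\}$ have at least two elements. For $P=g^t$, let every $\mu_i$ be the uniform measure on the numbers $\sum_{j<t}\epsilon_jg^j$ with $\epsilon_j\in\mathcal E$. Then the Hardy--Littlewood formula holds for every polynomial $F$ of degree $d\ge2$ with $h(F)\ge g^{Cd^3}$.
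\end{theorem}

Our results have two limitations. The number $h_0$ is effective but enormous, so for particular sets the papers cited above need far fewer variables. Also, when the limiting measures are singular, as in Theorem \ref{thm3}, we do not decide whether the local densities are positive at a prescribed point.

Several ingredients come from earlier work. Regularisation is due to Schmidt \cite{Schmidt} and was also used in \cite{CM}. Sorting monomials by the number of variables they involve is an idea of Gowers and Karam \cite{GK}, who studied restricted variables over a fixed finite field. Lemma \ref{unit} is a relative of Karam's theorem on disjoint rank \cite{Karam}, and we prove it by the differentiation argument of \cite{BDE,DK}. The use of H\"older's inequality to spread out a sparse variable is familiar from Vinogradov's method and, for digits, from \cite{GreenDigits}.

\subsection{Notation}
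We write $e(\theta)=e^{2\pi i\theta}$, and $\|\theta\|$ is the distance from $\theta$ to $\Z$. For a set $I$ of indices, $\x_I=(x_i)_{i\in I}$ and $w(\x_I)=\prod_{i\in I}w_i(x_i)$. Implied constants may depend on $d,s,K,g$ and the integral forms and vectors at hand, but not on $P$, the weights or the frequencies.

\section{Review of some basic estimates}

It follows directly from the definition that, for non-zero integers $c$,
\begin{equation}\label{hsub}
H_a(\theta+\theta')\le H_a(\theta)H_a(\theta'),\qquad |c|^{-1}H_a(\theta)\le H_a(c\theta)\le|c|H_a(\theta).
\end{equation}
We also have
\begin{equation}\label{hint}
\int_0^1H_a(\theta)^{-3}\,d\theta\le\sum_{q\ge1}\int_0^1(q+P^a\|q\theta\|)^{-3}\,d\theta\ll P^{-a}.
\end{equation}

Call a finitely supported random vector $Y$ \emph{positive} if $\widehat Y(\xi)=\E\,e(\xi\cdot Y)\ge0$ for all $\xi$. A \emph{Fej\'er variable of length $N$} is the difference of two independent uniform elements of $\{1,\dots,N\}$. It is positive and takes each value with probability at most $1/N$. It takes each integer value in $[-N/2,N/2]$ with probability at least $1/(2N)$.

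\begin{lemma}\label{compare}
Let $\mathcal T$ be a real $k$-linear form with $k\ge2$. For independent positive vectors put $B(Y_1,\dots,Y_k)=\E\,e(\mathcal T(Y_1,\dots,Y_k))$. Then $B\ge0$, and the following hold in each argument, for positive $Y$ and $Z$.
\begin{enumerate}
\item If $Z$ is a sum of $s$ independent copies of $Y$, then $B(Y,\dots)^s\le B(Z,\dots)$.
\item If $\widehat Y\le\widehat Z$, then $B(Y,\dots)\le B(Z,\dots)$.
\item If $\mathbb P(Y=y)\le C\,\mathbb P(Z=y)$ for all $y$, then $B(Y,\dots)\le CB(Z,\dots)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Averaging over $Y$ first shows that $B$ is a mean of values of $\widehat Y$. This gives $B\ge0$ and (2), and also (1) by H\"older's inequality. Averaging over another argument first shows that $B$ is the expectation of a non-negative function of $Y$, which gives (3).
\end{proof}

\begin{lemma}\label{product}
Let $k\ge2$, and let $\lambda_1,\dots,\lambda_k$ be positive integers with sum $a\le d$. If $u_1,\dots,u_k$ are independent Fej\'er variables of lengths $N_l=P^{\lambda_l}$, then
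\[
\E\,e(\theta u_1\cdots u_k)\ll H_a(\theta)^{-1/d}.
\]
\end{lemma}
\begin{proof}
We need a one-dimensional form of Davenport's Shrinking Lemma. If $M\ge1$, $M\varepsilon<1/2$ and $0<Z\le1$, then
\begin{equation}\label{shrink}
\#\{|u|\le M:\|\gamma u\|\le\varepsilon\}\le3Z^{-1}\#\{|u|\le ZM:\|\gamma u\|\le Z\varepsilon\}.
\end{equation}
To see this we use the integrality argument from Bernert's proof \cite{Bernert} of that lemma. Any two integer points $(u,v)$ with $|u|\le M$ and $|\gamma u-v|\le\varepsilon$ have determinant at most $2M\varepsilon<1$ in modulus, so they are proportional. These points are thus the multiples $t\mathbf v$, $|t|\le\rho$, of a single vector. The multiples with $|t|\le Z\rho$ are counted on the right, and \eqref{shrink} follows.

Assume that $N_k$ is the largest length, and call the expectation $\delta$. We have $\widehat{u_k}(\xi)\le\min(1,(N_k\|\xi\|)^{-2})$. Divide $\R/\Z$ into intervals of length $1/(8N_k)$ and take differences of the values of $u_1$ for which $\theta u_1\cdots u_{k-1}$ falls into one interval. This gives
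\[
\delta\ll(N_1\cdots N_{k-1})^{-1}\#\{|u_l|\le2N_l:\|\theta u_1\cdots u_{k-1}\|\le1/(8N_k)\}.
\]
Put $H=H_a(\theta)$ and $X=(H/3)^{1/d}$. Then $X\le P$, and we may assume $X\ge1$. Applying \eqref{shrink} to each $u_l$ in turn, with $Z=X/(2N_l)$, we obtain
\[
\delta\ll X^{1-k}\#\{|u_l|\le X:\|\theta u_1\cdots u_{k-1}\|\le X^{k-1}P^{-a}\}.
\]
A solution with non-zero product would give $H\le2X^{k-1}<H$. Hence there are $O(X^{k-2})$ solutions, and $\delta\ll X^{-1}$.
\end{proof}

The next lemma freezes a set of variables in a phase of small height. It is important that the cost depends on the size of this set and not on $n$.

\begin{lemma}\label{freeze}
Let $G=\sum_j\beta_jU_j$, where the $U_j$ are finitely many integral forms of degrees $a_j\le d$, and put $H=\prod_jH_{a_j}(\beta_j)$. Let $I\subset\{1,\dots,n\}$. Then for integral $\x\in[-P,P]^n$ we can write
\[
e(G(\x))=\sum_tc_t\,e(G(\mathbf y_t,\x_{I^c}))\prod_{i=1}^n\phi_{t,i}(x_i),
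\]
with integral $\mathbf y_t\in[-P,P]^I$, functions $|\phi_{t,i}|\le1$, and $\sum_t|c_t|\ll H^{|I|}$.
\end{lemma}
\begin{proof}
Write $\beta_j=b_j/q_j+\theta_j$, where $q_j$ attains the height. Put $q=\prod q_j$ and $X=H/q\ge1$, so that $|\theta_j|\le XP^{-a_j}$. Split the integers in $[-P,P]$ into $O(H)$ cells, each of diameter at most $P/X$ and contained in one class modulo $q$.

Let $\x_I$ lie in one of the $O(H^{|I|})$ products of cells, and fix a point $\mathbf y$ of this product. Modulo $1$, the difference $G(\x)-G(\mathbf y,\x_{I^c})$ equals $\sum_j\theta_j(U_j(\x)-U_j(\mathbf y,\x_{I^c}))$. This is a polynomial of degree at most $d$, with coefficients $O(1)$, in the quantities
\[
z_i=X(x_i-y_i)/P\quad(i\in I),\qquad z_i=x_i/P\quad(i\notin I),
\]
all of which lie in $[-1,1]$. Its exponential is a power series in the $z_i$ whose coefficients have absolute sum $O(1)$. We take the $\phi_{t,i}$ to be powers of $z_i$, restricted to the relevant cell if $i\in I$.
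\end{proof}

\section{Shapes and regular systems}

A monomial $x_{i_1}^{\lambda_1}\cdots x_{i_k}^{\lambda_k}$, with distinct indices and $\lambda_1\ge\dots\ge\lambda_k\ge1$, has \emph{shape} $\lambda=(\lambda_1,\dots,\lambda_k)$, \emph{length} $k$ and degree $|\lambda|=\sum\lambda_l$. We order the shapes with $|\lambda|\le d$ by length, breaking ties in any fixed way. The shape of a non-zero form is the largest shape among its monomials.

For a form $W$ of degree $|\lambda|$, let $h_\lambda(W)$ be the least $h$ for which \eqref{rank} holds up to monomials of shape smaller than $\lambda$. For any polynomial $W$, let $T_W^\lambda$ be the $k$-linear form on $\R^n$ whose coefficient at $(i_1,\dots,i_k)$ is the coefficient of $x_{i_1}^{\lambda_1}\cdots x_{i_k}^{\lambda_k}$ in $W$ if the indices are distinct, and zero otherwise.

\begin{lemma}\label{unit}
Let $W_1,\dots,W_m$ be integral forms of shape $\lambda$ and length $k$. Let $r\ge1$, $M=mr^{k-1}$ and $J\subset\{1,\dots,n\}$. Suppose that every non-trivial rational combination $W$ of the $W_j$ satisfies
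\[
h_\lambda(W)>2^{k+1}M^2+|J|.
\]
Then there are disjoint sets $I_1,\dots,I_k$ avoiding $J$, with at most $kM$ elements in total, and an integer $c\ne0$, such that the following holds. For each $j$ there are integral vectors $v_{l,t}$ supported on $I_l$, for $l\le k$ and $t\le r$, with
\begin{equation}\label{diag}
T^\lambda_{W_{j'}}(v_{1,t_1},\dots,v_{k,t_k})=\begin{cases}c&\text{if $j'=j$ and $t_1=\dots=t_k$,}\\0&\text{otherwise.}\end{cases}
\end{equation}
\end{lemma}
\begin{proof}
By an \emph{array} we mean a family of vectors $v_{l,t}\in\Q^n$, with $t\le r$ for $l<k$ and $t\le M$ for $l=k$, such that the sets $I_l=\bigcup_t\operatorname{supp}v_{l,t}$ are disjoint and avoid $J$. To an array we attach the $M\times M$ matrix $X$ with entries $T^\lambda_{W_j}(v_{1,t_1},\dots,v_{k,t_k})$. Its rows are indexed by $(j,t_1,\dots,t_{k-1})$ and its columns by $t_k$.

If a minor of $X$ is non-zero for some array, then it is non-zero for an integral array with at most $kM$ non-zero coordinates. Indeed, for fixed sets $I_l$ the minor is a polynomial of degree at most $kM$ in the coordinates. We may therefore set to zero all coordinates not occurring in one of its monomials. If this applies to $\det X$, we obtain \eqref{diag} with $c=\det X$ by replacing the $v_{k,t}$ with the combinations given by suitable columns of the adjugate of $X$.

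Suppose then that $\det X=0$ for all arrays. Among the minors that vanish for all arrays, choose one of least size, and view it as a polynomial $p$ in the entries. Let $(j_0,t_1,\dots,t_k)$ index an entry occurring in $p$. The corresponding partial derivative is, up to sign, a smaller and possibly empty minor. It is therefore non-zero at some array with at most $kM$ non-zero coordinates. Fix this array, and put $J'=J\cup I_1\cup\dots\cup I_k$.

Let $i_1,\dots,i_k\notin J'$ be distinct. Adding $z_l$ times the $i_l$-th unit vector to $v_{l,t_l}$, for each $l$, produces another array. So $p$ vanishes identically in $z_1,\dots,z_k$. In each entry of $X$, the coefficient of $\prod_{l\in S}z_l$ depends only on $\mathbf i_S=(i_l)_{l\in S}$. The full product $z_1\cdots z_k$ occurs only in the entries indexed by $(j,t_1,\dots,t_k)$, where its coefficient is $T^\lambda_{W_j}(i_1,\dots,i_k)$.

Let $c_j$ be the derivative of $p$ with respect to this entry at our array, and put $W=\sum c_jW_j$. Then $c_{j_0}\neq0$. Taking the coefficient of $z_1\cdots z_k$ in the Taylor expansion of $p$, we find
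\[
T_W^\lambda(i_1,\dots,i_k)=\sum_{\kappa\le2^kM^2}\xi_\kappa(\mathbf i_{S_\kappa})\,\eta_\kappa(\mathbf i_{S_\kappa^c})
\]
with rational-valued functions $\xi_\kappa,\eta_\kappa$ and non-empty proper subsets $S_\kappa$ of $\{1,\dots,k\}$. Here the non-linear terms have been grouped according to the entry, and the set $S$, which supply the factor $z_1$. For $k=1$ the sum is empty.

Multiply by $x_{i_1}^{\lambda_1}\cdots x_{i_k}^{\lambda_k}$ and sum over distinct $i_1,\dots,i_k\notin J'$. The left side becomes a positive multiple of the sum of those terms of $W$ which have shape $\lambda$ and avoid $J'$. On the right, dropping the condition that the indices are distinct only adds monomials of length less than $k$, and leaves $2^kM^2$ products of forms. Thus $h_\lambda(W)\le2^kM^2+|J'|$, contrary to our assumption.
\end{proof}

Let $\omega$ be a function on the non-negative integers. Let $\bU=(U_1,\dots,U_m)$ be a list of non-zero integral forms of degrees between $1$ and $d$, and let $J$ be a set of indices. We call $(\bU,J)$ \emph{$\omega$-regular} if, for every $\lambda$, each non-trivial rational combination $W$ of the $U_j$ of shape $\lambda$ has $h_\lambda(W)>\omega(m)+|J|$.

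\begin{lemma}\label{reg}
Any $m_0$ rational forms of degree at most $d$ lie in $\Q[\x_J,\bU]$ for some $\omega$-regular pair $(\bU,J)$, with $m+|J|$ bounded in terms of $d$, $m_0$ and $\omega$.
\end{lemma}
\begin{proof}
Begin with $J=\emptyset$ and with integral multiples of the non-constant given forms. If the current pair is not regular, some non-trivial combination of forms of shape $\lambda$ equals $W'+\sum_{i\le h}A_iB_i$. Here $h\le\omega(m)+|J|$, and $W'$ is zero or of smaller shape. Delete a form that occurs in this combination. If $|\lambda|\ge2$, add to the list integral multiples of the non-zero forms among $W',A_i,B_i$. If $|\lambda|=1$, then $W'=0$ and the $A_i$ are variables, whose indices we add to $J$. In either case $\Q[\x_J,\bU]$ does not shrink.

Record the number of forms of each shape, listing the shapes by decreasing degree and, within each degree, in decreasing order. This vector decreases lexicographically at every step, so no infinite sequence of steps exists. The new value of $m+|J|$ is bounded in terms of the old one. Hence the possible sequences of these vectors and of the values $|J|$ form a finitely branching tree without an infinite path. By K\"onig's lemma the tree is finite.
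\end{proof}

\section{The case of a regular system}

Throughout this section the measures $\mu_i$ satisfy \eqref{M}, and $|w_i|\le\mu_i$. If $x$ and $x'$ are independent with law $\mu_i$, let $Z_i$ be a sum of $s$ independent copies of $(x^a-x'^a)_{a\le d}$. By Fourier inversion and \eqref{M},
\begin{equation}\label{flat}
|Z_{i,a}|\le2sP^a,\qquad\mathbb P(Z_i=z)\le KP^{-d(d+1)/2}\quad(z\in\Z^d).
\end{equation}
Put $\sigma=d^{-1}(2s)^{-d}$.

\begin{lemma}\label{multi}
Let $\lambda$ have length $k\ge2$. Let $G$ be a real polynomial of degree at most $d$ with no monomial of length greater than $k$. Let $I_1,\dots,I_k$ be disjoint sets with union $I$, and let $v_{l,t}$, for $t\le r$, be integral vectors supported on $I_l$. Suppose that $T^\lambda_G(v_{1,t_1},\dots,v_{k,t_k})$ equals $\theta$ if $t_1=\dots=t_k$ and vanishes otherwise. Then, uniformly in $G$ and in the variables outside $I$,
\[
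\sum_{\x_I}w(\x_I)e(G(\x))\ll H_{|\lambda|}(\theta)^{-\sigma r}.
\]
\end{lemma}
\begin{proof}
A monomial of $G$ which meets every $I_l$ contains exactly one variable from each, and no other variable. The sum of these terms can therefore be written as $\mathcal T(\Phi_1,\dots,\Phi_k)$, where $\mathcal T$ is $k$-linear and $\Phi_l=(x_i^a)_{i\in I_l,\,a\le d}$.

View our sum as an expectation with respect to $\prod_{i\in I}\mu_i$. All other terms of $G$, and the factors $w_i/\mu_i$, give $1$-bounded functions which are independent of some block $\x_{I_l}$. One application of Cauchy--Schwarz for each block removes them. So the $2^k$-th power of the modulus of our sum is at most $B(Y_1,\dots,Y_k)$, where $Y_l$ is the difference of two independent copies of $\Phi_l$. By Lemma \ref{compare}(1), the $(2s)^k$-th power is at most $B(\mathbf Z_1,\dots,\mathbf Z_k)$, where $\mathbf Z_l=(Z_i)_{i\in I_l}$.

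Put $V_l=\sum_{t\le r}u_{l,t}v_{l,t}$, placed in the coordinates $(i,\lambda_l)$, where the $u_{l,t}$ are independent Fej\'er variables of length $P^{\lambda_l}$. Let $V_l'$ have independent Fej\'er coordinates, of length $CP^a$ in position $(i,a)$. If $C$ is a large constant, then $V_l+V_l'$ takes every value in the support of $\mathbf Z_l$ with probability $\gg P^{-|I_l|d(d+1)/2}$. By \eqref{flat} and Lemma \ref{compare}(3) we may replace $\mathbf Z_l$ by $V_l+V_l'$. By Lemma \ref{compare}(2) we may then replace it by $V_l$. Finally $\mathcal T(V_1,\dots,V_k)=\theta\sum_tu_{1,t}\cdots u_{k,t}$, so Lemma \ref{product} gives $B(V_1,\dots,V_k)\ll H_{|\lambda|}(\theta)^{-r/d}$.
\end{proof}

We come to the central estimate. Given $(\bU,J)$, write $a_j=\deg U_j$, $E=\sum_ja_j$ and $H_j=H_{a_j}(\beta_j)$. For fixed integral $\x_J\in[-P,P]^J$ put
\[
S(\beta)=\sum_{\x_{J^c}}w(\x_{J^c})\,e(\beta\cdot\bU(\x)).
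\]

\begin{lemma}\label{key}
There is a function $\omega$, depending only on $d$ and $s$, such that for every $\omega$-regular pair we have
\begin{equation}\label{L1}
\int_{[0,1]^m}|S(\beta)|\,d\beta\ll P^{-E}
\end{equation}
uniformly in $\x_J$. If moreover $w_i=\mu_i$ and the $\mu_i$ are admissible, then
\begin{equation}\label{tail}
\lim_{Q\to\infty}\limsup_{P\to\infty}\ \sup_{\x_J}P^E\int_{\max_jH_j>Q}|S(\beta)|\,d\beta=0.
\end{equation}
\end{lemma}
\begin{proof}
List the $U_j$ by non-decreasing shape, and let $U_1,\dots,U_\ell$ be those of length one, that is, the diagonal forms. Write $\beta'=(\beta_1,\dots,\beta_\ell)$ and
\[
E'=\sum_{j\le\ell}a_j,\qquad G=\sum_{j>\ell}\beta_jU_j,\qquad H=\prod_{j>\ell}H_j.
\]

\emph{Choice of variables.} Apply Lemma \ref{unit} repeatedly with $k=r=1$. This gives disjoint sets $L_0,\dots,L_{2s}$ avoiding $J$, each of size at most $m$, such that the diagonal forms of each degree remain linearly independent when restricted to any one $L_\nu$. Let $L$ be their union, and put $A=(2s+1)m+4$.

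Choose integers $r_j$, for $j>\ell$, recursively so that
\begin{equation}\label{rj}
\sigma r_j\ge mA+\sum_{\ell<j'<j}dm\,r_{j'}^{d-1}.
\end{equation}
Apply Lemma \ref{unit} with $r=r_j$ to the forms having the same shape as $U_j$, avoiding $J\cup L$. We obtain vectors satisfying \eqref{diag} for $U_j$, supported on a set $I^{(j)}$ of size at most $dm\,r_j^{d-1}$. All these applications are legitimate once $\omega(m)$ is large enough in terms of $d$, $s$ and $m$.

\emph{The non-diagonal forms.} We claim that, for all weights $|w_i|\le\mu_i$ and all fixed $\x_{J\cup L}$ in the range $[-P,P]$,
\begin{equation}\label{point}
\sum_{\x_{(J\cup L)^c}}w(\x_{(J\cup L)^c})\,e(G(\x))\ll H^{-A}.
\end{equation}
This is trivial if $\ell=m$. Otherwise take $j>\ell$, fix all variables outside $I^{(j)}$, and apply Lemma \ref{freeze} to $\sum_{j'>j}\beta_{j'}U_{j'}$ and the set $I^{(j)}$. The functions $\phi_{t,i}$ can be absorbed into the weights. The remaining phase is $\sum_{\ell<j'\le j}\beta_{j'}U_{j'}$.

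If $\lambda$ is the shape of $U_j$, then $T^\lambda$ vanishes for all forms of smaller shape. So by \eqref{diag}, Lemma \ref{multi} applies with $\theta=c\beta_j$. The left side of \eqref{point} is therefore
\[
\ll H_j^{-\sigma r_j}\prod_{j'>j}H_{j'}^{|I^{(j)}|}.
\]
Taking the geometric mean over $j$ and using \eqref{rj}, we obtain \eqref{point}.

\emph{The diagonal forms.} Write $\sum_{j\le\ell}\beta_jU_j=\sum_{i,a}\gamma_{i,a}x_i^a$, where $\gamma_i\in\R^d$ depends linearly on $\beta'$. By orthogonality, $\int\prod_{i\in L_\nu}|f_{w_i}(\gamma_i)|^{2s}\,d\beta'$ is at most the probability that
\[
\sum_{i\in L_\nu}c_{j,i}Z_{i,a_j}=0\qquad(j\le\ell),
\]
where $c_{j,i}$ is the coefficient of $x_i^{a_j}$ in $U_j$. These linear equations are independent, so by \eqref{flat} the probability is $O(P^{-E'})$. H\"older's inequality now yields
\begin{equation}\label{mean}
\int\prod_{i\in L\setminus L_0}|f_{w_i}(\gamma_i)|\,d\beta'\ll P^{-E'}.
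\end{equation}

\emph{Combining the estimates.} Apply Lemma \ref{freeze} to $G$ and the set $L$. In each resulting term, the sum over $\x_L$ factorises. The sum over the other variables has the form \eqref{point}, once the diagonal phases are absorbed into the weights. Hence
\[
S(\beta)\ll H^{-A}\sum_t|c_t|\prod_{i\in L}|f_{w_i\phi_{t,i}}(\gamma_i)|,\qquad\sum_t|c_t|\ll H^{|L|},
\]
where $c_t$ and $\phi_{t,i}$ do not depend on $\beta'$. By \eqref{mean},
\begin{equation}\label{both}
\int|S(\beta)|\,d\beta'\ll H^{-4}P^{-E'}.
\end{equation}
Together with \eqref{hint}, this proves \eqref{L1}.

\emph{The tail.} By \eqref{both} and \eqref{hint}, the region $H>Q_1$ contributes $O(Q_1^{-1}P^{-E})$. The set of $(\beta_j)_{j>\ell}$ with $H\le Q_1$ has measure $O(Q_1^3P^{E'-E})$. On this set, $e(G(\x))$ is the product of a function of period $q\le Q_1$ and a smooth function of $\x/P$ with derivatives $O_{Q_1}(1)$. Multiply the latter by a fixed cutoff equal to $1$ on $[-1,1]^n$, and expand both factors in Fourier series. On $[-P,P]^n$ this gives
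\[
e(G(\x))=\sum_\xi c_\xi e(\xi\cdot\x),\qquad\sum_\xi|c_\xi|\max_iH_1(\xi_i)\ll_{Q_1}1,
\]
where $H_1(\xi_i)$ denotes the height in degree one. Consequently
\[
|S(\beta)|\le\sum_\xi|c_\xi|\prod_{i\in L}\big|f_{\mu_i}(\gamma_i+(\xi_i,0,\dots,0))\big|.
\]
By \eqref{mean}, the terms in which some $\xi_i$ has height above $Q_2$ contribute $O_{Q_1}(Q_2^{-1}P^{-E})$ to the integral.

For the other terms, suppose that $\max_jH_j>Q\ge Q_1$. Then the maximum is attained at some $j\le\ell$. A fixed non-zero multiple of $\beta_j$ is a fixed integral combination of the $\gamma_{i,a_j}$ with $i\in L_0$. By \eqref{hsub}, for one such $i$ the argument of $f_{\mu_i}$ has a coordinate of height $\gg Q^{1/m}/Q_2$. By \eqref{W} this factor is as small as we please when $Q$ and $P$ are large, and \eqref{mean} applies to the factors with $i\notin L_0$. Choosing $Q_1$, $Q_2$ and $Q$ large, in this order, proves \eqref{tail}.
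\end{proof}

\section{The case of a general system}

\begin{proof}[Proof of Theorem \ref{thm1}]
Expand each homogeneous part of each $F_j$ in powers of $x_1$. This produces at most $Rd^2$ non-constant coefficients, which are forms in $x_2,\dots,x_n$. Apply Lemma \ref{reg} to them, with $\omega$ from Lemma \ref{key}. We obtain a regular pair $(\bU,J)$, not involving $x_1$, with $m+|J|$ bounded in terms of $d,R,s$. Choose $h_0$ so that always $h_0>m+|J|+1$.

Give $U_t$ weight $a_t$ and each variable weight $1$. Then
\[
F_j=\sum_{t:\,a_t=d_j}b_{jt}U_t+\Psi_j,
\]
where $\Psi_j$ is a rational polynomial of weighted degree at most $d_j$ in $x_1$, $\x_J$ and the $U_t$ with $a_t<d_j$. For each $a$, the rows $(b_{jt})_t$ with $d_j=a$ are linearly independent. Otherwise a non-trivial combination of leading forms would lie in the ideal generated by $x_1$, $\x_J$ and the $U_t$ of degree less than $a$. Its rank would then be at most $m+|J|+1$.

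We may therefore solve the equations $\bF=\bN$ for $R$ of the $U_t$, one degree at a time, starting with the lowest. Call the remaining $U_t$ \emph{free}; their degrees add up to $E-D$. The system becomes equivalent to
\[
\bU(\x)=\Theta(x_1,\x_J,\bU_{\rm free}(\x),\bN).
\]
Here $\Theta_t$ is a polynomial of weighted degree at most $a_t$, if $N_j$ is given weight $d_j$, and $\Theta_t=U_t$ when $U_t$ is free. Let $c$ be a common denominator for the coefficients of $\Theta$.

For fixed $\x_J$ and $\bu\in\Q^m$, let $\Lambda(\bu)$ be the sum of $\prod_{i\notin J\cup\{1\}}w_i(x_i)$ over the solutions of $\bU(\x)=\bu$. Then
\begin{equation}\label{fibre}
\Sigma(\bN)=\sum_{\x_J}w(\x_J)\sum_{\bu_{\rm free}}\sum_{x_1}w_1(x_1)\,\Lambda\big(\Theta(x_1,\x_J,\bu_{\rm free},\bN)\big),
\end{equation}
where $\bu_{\rm free}$ runs over the $O(P^{E-D})$ integer points of a box $|u_t|\ll P^{a_t}$. For $\bu\in c^{-1}\Z^m$ we have
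\[
\Lambda(\bu)=c^{-m}\int_{[0,c]^m}S(\beta)e(-\beta\cdot\bu)\,d\beta,
\]
and $S(\beta)$ does not depend on $x_1$. Insert this into \eqref{fibre} and sum over $x_1$ first. Since $\beta\cdot\Theta$ has degree at most $d$ in $x_1$, this sum is at most $\sup|f_{w_1}|$ in modulus. By \eqref{L1} we conclude that $\Sigma(\bN)\ll P^{E-D}P^{-E}\sup|f_{w_1}|$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The uniform measure on $[1,P]$ satisfies \eqref{M} for $s>d(d+1)/2$, by Vinogradov's mean value theorem \cite{BDG}. Replace $1_{\mathcal A}$ by $\delta1_{[1,P]}$ one variable at a time. Each of the $n$ errors is $O(\eta P^{n-D})$, by Theorem \ref{thm1} with the variable in question in the role of $x_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
For (a) we prove the stronger statement
\begin{equation}\label{equi}
\lim_{Q\to\infty}\limsup_{P\to\infty}\ \sup_{\bN}\max_{\bN'\in\mathcal W_Q(\bN)}P^D|\Sigma(\bN)-\Sigma(\bN')|=0.
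\end{equation}
Given $\varepsilon>0$, choose $Q_0$ so that the integral in \eqref{tail} over $\max H_j>Q_0$ is at most $\varepsilon P^{-E}$ for large $P$. Suppose that $\bu-\bu'\in Q_0!\,\Z^m$ and $|u_t-u_t'|\le\eta P^{a_t}$ for all $t$. If $\max H_j\le Q_0$, then $e(\beta\cdot(\bu-\bu'))=1+O(Q_0\eta)$. Hence, by \eqref{L1},
\[
\Lambda(\bu)-\Lambda(\bu')\ll(\varepsilon+Q_0\eta)P^{-E}.
\]
This also holds if $\bu$ is not integral, as both terms then vanish.

Now let $\bN'\in\mathcal W_Q(\bN)$, where $Q$ is so large that $cQ_0!$ divides $Q!$. We may assume $N_j\ll P^{d_j}$, for otherwise $\Sigma(\bN)=\Sigma(\bN')=0$. The values of $\Theta$ at $\bN$ and at $\bN'$ then satisfy the above conditions with $\eta\ll1/Q$. By \eqref{fibre}, $\Sigma(\bN)-\Sigma(\bN')\ll(\varepsilon+Q_0/Q)P^{-D}$, and \eqref{equi} follows.

For (b) we have $D=d(d+1)/2$ and $\sum_{\bN}\Sigma(\bN)e(\alpha\cdot\bN)=|f_\mu(\alpha)|^{2s}$. Given $0<\varepsilon<1$, fix $Q$ so that $|\Sigma-\Sigma_Q|\le\varepsilon P^{-D}$ for large $P$. Since $\Sigma_Q\le|\mathcal W_Q(\mathbf 0)|^{-1}\ll_QP^{-D}$, we get $\Sigma(\mathbf0)\ll P^{-D}$, which is \eqref{M}.

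Both $\Sigma$ and $\Sigma_Q$ are supported in $|N_a|\le(2s+1)P^a$, so their Fourier transforms differ by $O(\varepsilon)$. Moreover $\Sigma_Q$ is the convolution of $\Sigma$ with the uniform measure on $\mathcal W_Q(\mathbf 0)$, which is a product of arithmetic progressions. For each $a$ it follows that
\[
|f_\mu(\alpha)|^{2s}\le O(\varepsilon)+O_Q\big((P^a\|Q!\,\alpha_a\|)^{-1}\big).
\]
As $P^a\|Q!\,\alpha_a\|\ge H_a(\alpha_a)-Q!$, this proves \eqref{W}.
\end{proof}

It remains to put the main term into its usual form. Let $\mathbb G=\R\times\widehat\Z$, and let $\bF^*$ be the system of leading forms of $\bF$.

\begin{lemma}\label{euler}
Assume \eqref{equi}. Suppose that for each $i$ the law of $(x/P,x)$ under $\mu_i$ converges weakly to a measure $\nu_i$ on $\mathbb G$. Then the image of $\prod\nu_i$ under $(\mathbf t,\mathbf z)\mapsto(\bF^*(\mathbf t),\bF(\mathbf z))$ has a continuous density $\rho$ on $\mathbb G^R$, and uniformly in $\bN$,
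\[
\Sigma(\bN)=\big(\rho((N_jP^{-d_j})_j,\bN)+o(1)\big)P^{-D}.
\]
If each $\nu_i$ is a product of measures on $\R$ and on the $\Z_p$, then $\rho=\mathfrak I\prod_p\chi_p$, where $\mathfrak I$ and $\chi_p$ are the real and $p$-adic densities. The product converges uniformly and is positive wherever all its factors are.
\end{lemma}
\begin{proof}
Regard $P^D\Sigma(\bN)$ as a function of the point $((N_jP^{-d_j})_j,\bN)\in\mathbb G^R$. These points, each given mass $P^{-D}$, equidistribute with respect to Haar measure. The functions are supported in a fixed compact set. By \eqref{equi} they are asymptotically equicontinuous, and they are bounded because $\Sigma_Q\ll_QP^{-D}$. By the Arzel\`a--Ascoli argument, every subsequence has a further subsequence converging uniformly to a continuous function. Any such limit is the density of the stated image measure, so the whole sequence converges.

In the product case, $\rho$ is the product of its marginals on $\R^R$, on $\Z_p^R$ for $p\le M$, and on $\prod_{p>M}\Z_p^R$. All of these are continuous. The last has mean $1$, and its oscillation tends to $0$ as $M\to\infty$ by the uniform continuity of $\rho$. Hence it tends uniformly to $1$.
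\end{proof}

\section{The case of missing digits}

Here the digits allow us to split each variable into $d$ independent summands, so no regularisation is needed. On the other hand \eqref{flat} is not available, and we must choose which digits to use according to the frequency.

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $S(\alpha)=\sum_{\x}\prod_i\mu_i(x_i)\,e(\alpha F(\x))$. It suffices to prove
\begin{equation}\label{digit}
S(\alpha)\ll H_d(\alpha)^{-4}.
\end{equation}
Indeed, \eqref{hint} then gives \eqref{L1} and \eqref{tail} for this sum, with $E=d$. The estimate \eqref{equi} follows as in the proof of Theorem \ref{thm2}(a), with $\Lambda=\Sigma$.

Put $b=g^d$, $\tau=\lfloor t/d\rfloor$ and $P_1=b^\tau\asymp P$, and fix the digits in positions $d\tau$ and above. Up to a fixed shift we then have $\x=\sum_{l=1}^dg^{l-1}\mathbf y_l$. The $dn$ coordinates of $\mathbf y_1,\dots,\mathbf y_d$ are independent copies of $\sum_{j<\tau}\epsilon_jb^j$. In these variables $F$ has leading form $W=F^*(\sum_lg^{l-1}\mathbf y_l)$.

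Let $\lambda=(1,\dots,1)$, of length $d$. We claim that $h_\lambda(W)\ge2^{-d}h(F)$. To see this, take a decomposition of $W$ as in the definition of $h_\lambda$ and extract the part that is linear in each $\mathbf y_l$. Monomials of smaller shape disappear, and each product gives at most $2^d$ products. Setting all $\mathbf y_l$ equal then yields a decomposition of a non-zero multiple of $F^*$.

Let $r=g^{C_1d^2}$, with a large absolute integer $C_1$. If $C$ is large enough, Lemma \ref{unit} applies to $W$ with $m=1$ and $J=\emptyset$. It gives sets $I_l$, whose union $I$ has at most $dr^{d-1}$ elements, and vectors satisfying \eqref{diag}. As in Lemma \ref{multi},
\[
|S(\alpha)|^{2^d}\le B(Y_1,\dots,Y_d),
\]
where now $\mathcal T=\alpha T_W^\lambda$. The vector $Y_l\in\Z^{I_l}$ has independent coordinates, each with characteristic function $\prod_{j<\tau}|\varphi(b^j\xi)|^2$, where $\varphi(\xi)=|\mathcal E|^{-1}\sum_{\epsilon\in\mathcal E}e(\epsilon\xi)$.

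Let $\Delta\ne0$ be a difference of two permitted digits, so that $|\varphi(\xi)|^2\le\exp(-\|\Delta\xi\|^2/g^2)$. Let $\psi$ be the characteristic function of a Fej\'er variable of length $b$. Then $\psi(\xi)\ge\exp(-O(b^2\|\xi\|^2))$ for $\|\xi\|\le1/(2b)$. Put $\eta=1/(b|I|)$. Treating the ranges $\|\Delta\xi\|\le1/(2b)$ and $\|\Delta\xi\|>1/(2b)$ separately, we find a positive integer $s$, at most an absolute multiple of $g^2b^2\log(1/\eta)$, such that
\[
|\varphi(\xi)|^{2s}\le\eta+(1-\eta)\psi(\Delta\xi)\qquad\text{for all }\xi.
\]
The right side is the characteristic function of $\Delta\zeta$, where $\zeta$ is $0$ with probability $\eta$ and is otherwise Fej\'er of length $b$. The law of $\zeta$ is at most $1+\eta b$ times the Fej\'er law.

Choose a block of positions $\tau_0\le j<\tau_0+\tau_1$ inside $[0,\tau)$, and put $X=b^{\tau_1}$. Apply Lemma \ref{compare}(1) in every argument. By part (2) we may discard the digits outside the block and replace the others by copies of $\Delta\zeta$. By part (3) we may then replace each $\zeta$ by a Fej\'er variable, at a total cost of $(1+\eta b)^{\tau_1|I|}\le X$. Every coordinate has now become $\Delta b^{\tau_0}$ times a Fej\'er variable of length $X$. The last paragraph of the proof of Lemma \ref{multi}, with $X$ in place of $P$, gives
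\begin{equation}\label{block}
|S(\alpha)|^{(2s)^d}\ll X\cdot H^X(b^{d\tau_0}\alpha)^{-r/d},
\end{equation}
where $H^X(\theta)=\min_{q\ge1}(q+X^d\|q\theta\|)$.

Put $H=H^{P_1}(\alpha)\asymp H_d(\alpha)$, which we may assume to be large. We claim that the block can be chosen so that
\[
X\ll H^2\qquad\text{and}\qquad H^X(b^{d\tau_0}\alpha)\gg H^{1/2}.
\]
If $H^2\ge P_1$, we take all positions. Otherwise let $X$ be the least power of $b$ with $X\ge H^2$. Write $\alpha=a/q+\theta$ with $(a,q)=1$ and $H=q+qP_1^d|\theta|$.

If $q\ge H^{1/2}$, we take the lowest digits, so $\tau_0=0$. For $1\le q'<q$ we have $\|q'\alpha\|\ge1/q-q|\theta|\ge1/(2H)$, and hence $X^d\|q'\alpha\|\ge H$. Thus $H^X(\alpha)\ge q\ge H^{1/2}$.

If $q<H^{1/2}$, we take the highest digits, so $b^{\tau_0}=P_1/X$. Then $qb^{d\tau_0}\alpha\equiv\pm(H-q)X^{-d}$ modulo $1$. Since $X^d\ge H^4$, this number has $H^X$-height at least $H-q\ge H/2$. By \eqref{hsub}, $H^X(b^{d\tau_0}\alpha)\ge H/(2q)\ge H^{1/2}/2$.

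This proves the claim, and \eqref{block} becomes $|S(\alpha)|^{(2s)^d}\ll H^{2-r/(2d)}$. Since $s$ is at most an absolute multiple of $C_1d^3g^{2d+2}\log g$, we have $r/(2d)-2\ge4(2s)^d$ when $C_1$ is large enough. This gives \eqref{digit} and completes the proof.
\end{proof}

\end{document}
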